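\documentclass[10pt,letterpaper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem~\ref{main}}
\newtheorem*{contracttheorem}{Theorem~\ref{contract}}
\newtheorem*{handletheorem}{Theorem~\ref{handle}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}

\begin{document}

\title{Higher filling functions of $\Aut(F_n)$ and $\Out(F_n)$\\ via relative twisting}
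\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridson and Vogtmann asked for the higher dimensional isoperimetric functions of
$\Aut(F_n)$ and $\Out(F_n)$. We determine the homological ones in a stable range:
when $n\ge 2k+1$, the volume needed to fill $k$-cycles of volume $V$ grows like
$\exp(V^{1/k})$. For $k\ge 3$ this is also the $k$-th order Dehn function. The hard
cycles are built from Dehn twists and are detected by a relative twisting number
with values in $\ZZ^2$. The upper bound holds in every rank, and the lower bound
also holds for handlebody groups.
\end{abstract}

\maketitle

\section{Introduction}

The groups $\Aut(F_n)$ and $\Out(F_n)$ are usually studied by comparison with mapping
class groups and with $\GL_n(\ZZ)$. Isoperimetric inequalities are one place where
the comparison fails. For $n\ge3$ both groups have exponential Dehn function. The
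upper bound is due to Hatcher and Vogtmann \cite{HV}, and the lower bound to Bridson
and Vogtmann \cite{BV95,BV12} and Handel and Mosher \cite{HM}. In their problem list
\cite{BV06}, Bridson and Vogtmann ask for the higher dimensional isoperimetric
functions of $\GL_n(\ZZ)$, $\Aut(F_n)$ and $\Out(F_n)$.

For $\GL_n(\ZZ)$, Leuzinger and Young \cite{LY} showed that $k$-cycles of volume $V$
can be filled with the Euclidean volume $V^{(k+1)/k}$ once $n$ is large compared with
$k$. Mapping class groups satisfy polynomial inequalities in all dimensions
\cite{BD}. For $\Aut(F_n)$ and $\Out(F_n)$, a combing such as the one in \cite{HV}
gives a bound that is exponential in the diameter of the cycle, hence exponential in
$V$. For $k\ge 2$ we know of no better upper bound in the literature, and of no
superpolynomial lower bound.

Our lower bound has a parallel in G\"ultepe's work on Dehn twists \cite{Gu}. Having no annular
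projection for $\Out(F_n)$, she measures the effect of a twist by the relative
twisting number of Clay and Pettet \cite{CP}, read from ends in the universal cover.
Large twisting then forces a folding line through graphs in which the core of the
twist is short. We apply a similar twisting number to two twists at a time, with cores that are
never short together, and to fillings in place of paths. We obtain the following
theorem, in which $\FV^{k+1}$ is the homological filling function for $k$-cycles and
$\delta^k$ is its analog for $k$-spheres.

\begin{theorem}\label{main}
Let $k\ge1$, $n\ge 2$, and let $G$ be $\Aut(F_n)$ or $\Out(F_n)$. Then
\begin{enumerate}
\item $\FV^{k+1}_G(V)\preceq \exp(V^{1/k})$;
\item if $n\ge 2k+1$, then $\FV^{k+1}_G(V)\simeq \exp(V^{1/k})$.
\end{enumerate}
For $k\ge3$ both statements hold for $\delta^k_G$, and for $k=2$ the first one does.
\end{theorem}

Thus for each $k$ the function $\FV^{k+1}$ is determined in all but finitely many
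ranks. Some restriction on $n$ is necessary, because $\FV^{k+1}$ is linear once $k$
reaches the virtual cohomological dimension, which is $2n-3$ for $\Out(F_n)$ and
$2n-2$ for $\Aut(F_n)$. Between $(n-1)/2$ and that dimension we prove only the upper
bound. We also leave open the lower bound for $\delta^2$, since our $2$-cycles are
tori. We now describe the three ingredients of the proof.

\medskip\noindent{\bf Relative twisting and area:}
The twisting number of \cite{CP,Gu} records how far something winds around the axis
of a cyclic subgroup. We replace the cyclic subgroup by a free factor $A$ of rank
two and record the winding in $H_1(A)=\ZZ^2$. This twisting number can jump by a
long vector between adjacent marked graphs, provided the vector is represented by a
short loop. However, the jumps available at any one graph span bounded
\emph{area}. A commutator of two Dehn twists, of word length about $L$, encloses
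area at least $2^L$. Taking products of $k$ such loops we get the lower bound.

\begin{theorem}\label{lower}
If $n\ge 2k+1$, then $\FV^{k+1}_{\Out(F_n)}(V)\succeq\exp(V^{1/k})$.
\end{theorem}

The commutators are of the kind used in \cite{BV95}, and passing to the minimal
subtree of a free factor is the retraction technique of \cite{HM}. Products of hard
loops were used by Young \cite{Yo} to separate $\FV^3$ from $\delta^2$.

\medskip\noindent{\bf Contracting a ball:}
For the upper bound we need a contraction of each ball that takes exponential time
and stays inside a ball of proportional radius. We build one by gluing copies of a
tree along growing subtrees, as in the geometric approximations of Levitt and Paulin
\cite{LP}. It is an algebraic relative of the sphere surgery in \cite{HV}. Write
$B(r)$ for the ball of radius $r$ about $1$ in a word metric $d$.

\begin{theorem}\label{contract}
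There is a constant $C$ such that for every $r\ge1$ there are maps
$\Phi_0,\dots,\Phi_J\colon B(r)\to\Aut(F_n)$, with $J\le e^{Cr}$, such that $\Phi_0$
is constant equal to $1$, $\Phi_J$ is the inclusion, and
\[
d(\Phi_jg,\Phi_jg')\le C\,d(g,g'),\qquad d(\Phi_jg,\Phi_{j+1}g)\le C,\qquad
d(\Phi_j1,1)\le C .
\]
\end{theorem}

\medskip\noindent{\bf From diameter to volume:}
A $k$-cycle of volume $V$ can have diameter comparable to $V$, so
Theorem~\ref{contract} by itself gives only the bound $e^V$. Gromov's filling radius
inequality \cite{Gr} suggests that the relevant scale is $V^{1/k}$. We need a version
of that inequality which also counts simplices. We get it by adapting Papasoglu's
minimal separation argument \cite{Pa} to chains.

\medskip
Finally, our cycles lift to the handlebody group $\mathcal H_n$, the mapping class
group of a handlebody of genus $n$. The case $k=1$ of the next theorem corresponds to
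the exponential Dehn function found by Hamenst\"adt and Hensel \cite{HH}.

\begin{theorem}\label{handle}
If $n\ge 2k+1$, then $\FV^{k+1}_{\mathcal H_n}(V)\succeq\exp(V^{1/k})$.
\end{theorem}

\section{Preliminaries}

\subsection{Chains and filling functions}

The groups $\Aut(F_n)$, $\Out(F_n)$ and $\mathcal H_n$ are of type $F_\infty$
\cite{CV,Mc}. A group $G$ of this type acts freely on a contractible CW complex $X$
with finitely many orbits of cells in each dimension. The \emph{mass} of an integral
chain is the sum of the absolute values of its coefficients. We let $\FV^{k+1}_G(V)$
be the least $M$ such that every $k$-cycle in $X$ of mass at most $V$ bounds a chain
of mass at most $M$.

We write $f\preceq f'$ if $f(V)\le Cf'(CV+C)+CV+C$ for some $C$, and $f\simeq f'$ if
also $f'\preceq f$. Up to $\simeq$, the function $\FV^{k+1}_G$ does not depend on
$X$, and $\exp(cV^{1/k})$ does not depend on $c>0$. The Dehn function $\delta^k_G$ is
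defined in the same way with spheres and balls. It is known that
\begin{equation}\label{compare}
\delta^2_G\preceq \FV^3_G,\qquad \delta^k_G\simeq\FV^{k+1}_G\quad\text{for }k\ge3;
\end{equation}
see \cite{ABDY} and the references there.

It is convenient to work in $G$ itself, with a left invariant word metric. Let
$C_j(G)$ be the free abelian group on tuples $(g_0,\dots,g_j)$, with the usual
boundary map. We put the empty tuple in degree $-1$, so $0$-cycles are reduced. A
chain is \emph{$\rho$-small} if each of its tuples has diameter at most $\rho$.

\begin{lemma}\label{coarse}
Let $f$ be nondecreasing. Then $\FV^{k+1}_G\preceq f$ if and only if for every $\rho$
there are $\rho'$ and $C$ such that each $\rho$-small $k$-cycle of mass at most $V$
bounds a $\rho'$-small chain of mass at most $Cf(CV+C)+CV+C$.
\end{lemma}

\begin{proof}
Both $C_*(X)$ and $C_*(G)$ are free resolutions of $\ZZ$ over $\ZZ G$. So there are
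equivariant chain maps $\iota\colon C_*(X)\to C_*(G)$ and
$\pi\colon C_*(G)\to C_*(X)$, and equivariant homotopies $h$ and $h'$ with
$1-\iota\pi=\partial h+h\partial$ and $1-\pi\iota=\partial h'+h'\partial$. In each
degree there are finitely many orbits of cells and of $\rho$-small tuples. Hence, on
cellular or $\rho$-small chains, these four maps multiply mass by a bounded factor,
and $\iota$ and $h$ have uniformly small values. If $z$ is a $\rho$-small cycle and
$\pi z=\partial c$, then $z=\partial(\iota c+hz)$. If $z$ is a cellular cycle and
$\iota z=\partial c$, then $z=\partial(\pi c+h'z)$. These formulas give the two
implications.
\end{proof}

\begin{lemma}\label{section}
For $n\ge2$ we have $\FV^{k+1}_{\Out(F_n)}\preceq\FV^{k+1}_{\Aut(F_n)}$.
\end{lemma}

\begin{proof}
Mosher \cite{Mo} proved that a surjection of finitely generated groups with
nonelementary hyperbolic kernel has a Lipschitz set-theoretic section. Lift a small
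cycle to $\Aut(F_n)$ by such a section, fill it there, project the filling, and apply
Lemma~\ref{coarse}.
\end{proof}

\subsection{Trees, collapses and spines}

Write $F=F_n$. All $F$-trees below are simplicial and the actions are free. A
\emph{collapse} is an equivariant simplicial surjection whose point preimages are
connected.

The graph $\calK$ has a vertex for each minimal $F$-tree without vertices of valence
two, up to equivariant isomorphism. These are the universal covers of marked graphs.
Two vertices are adjacent if one collapses to the other. This is the $1$-skeleton of
the spine of Outer space \cite{CV}.

The graph $\calA$ is the pointed version. Its vertices are $F$-trees $T$ with a base
vertex $o$, such that $T$ is the convex hull of $Fo$ and every vertex outside $Fo$
has valence at least three. Any pointed $F$-tree $T$ determines a vertex $[T]$ of
$\calA$: take the hull of $Fo$ and erase superfluous vertices. If there is a pointed
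collapse $T\to T'$, then $[T]$ and $[T']$ are equal or adjacent.

Both graphs are connected and locally finite. The groups $\Out(F)$ and $\Aut(F)$ act
on $\calK$ and $\calA$ respectively, with finite stabilizers and finite quotient, so
the orbit maps are quasi-isometries. An automorphism $g$ acts by precomposing the
action, or the marking, with $g^{-1}$.

\section{Relative twisting in a free factor of rank two}\label{sec:tw}

In this section we define the twisting number and show that it sends small triangles
to triangles of bounded area. Fix a free factor $A<F$ of rank two, and a nontrivial
element $t\in F$ whose fixed ends $t^{\pm\infty}$ are not ends of $A$.

Let $T$ be a vertex of $\calK$ and let $T_A\subset T$ be the minimal $A$-subtree. Let
$p$ and $q$ be the projections of $t^{-\infty}$ and $t^{+\infty}$ to $T_A$. Give the
graph $\Gamma=T_A/A$ the cell structure whose vertices are its branch points and the
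images $\bar p,\bar q$ of $p,q$. Since $\Gamma$ has rank two, it has at most five
edges. For $h\in H_1(A)=H_1(\Gamma)$, let $\|h\|_T$ be the mass of $h$ as a cellular
cycle in $\Gamma$.

\begin{definition}
Project $[p,q]$ to $\Gamma$ and close it up by an embedded arc from $\bar q$ to
$\bar p$, chosen once for each $T$. The arc is trivial if $\bar p=\bar q$. The class
of this loop is the \emph{relative twisting number} $\tw(T)\in H_1(A)\cong\ZZ^2$.
\end{definition}

\begin{lemma}\label{collapse}
If $T$ collapses to $T'$, then $\|h\|_{T'}\le\|h\|_T\le5\|h\|_{T'}$ for all $h$, and
$\|\tw(T)-\tw(T')\|_{T'}\le10$.
\end{lemma}

\begin{proof}
A collapse sends segments onto segments. So it sends $T_A$ onto $T'_A$, and $p,q$ to
the corresponding projections $p',q'$. Hence $\Gamma'=T'_A/A$ is obtained from
$\Gamma$ by collapsing a forest of edges, and $\|h\|_{T'}\le\|h\|_T$. Write $h$ as a
sum of embedded circles in $\Gamma$ without cancellation. Each circle has at most
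five edges, and at least one of them survives. Thus $\|h\|_T\le5\|h\|_{T'}$.

The segment $[p,q]$ maps onto $[p',q']$. So $\tw(T)-\tw(T')$ is the difference of the
two closing arcs, viewed in $\Gamma'$, and each of these crosses each edge at most
once.
\end{proof}

\begin{proposition}\label{area}
If $T_1$ and $T_2$ are within distance $\rho$ of $T_0$ in $\calK$, then the triangle
in $H_1(A;\RR)$ with vertices $\tw(T_0),\tw(T_1),\tw(T_2)$ has area at most
$(50\rho5^\rho)^2$, where the integer lattice has covolume one.
\end{proposition}

\begin{proof}
By Lemma~\ref{collapse}, the change of $\tw$ along an edge of $\calK$ has norm at
most $50$ at both endpoints, and the norm changes by a factor of at most $5$. Hence
$\|\tw(T_i)-\tw(T_0)\|_{T_0}\le 50\rho5^\rho$ for $i=1,2$. For any $T$, the
coefficients on the two edges outside a maximal tree of $\Gamma$ give an isomorphism
$H_1(A)\to\ZZ^2$. Therefore $|\det(h,h')|\le\|h\|_T\|h'\|_T$ for all $h,h'$, and the
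bound follows.
\end{proof}

\section{Dehn twists and the lower bound on filling volume}

In this section we prove Theorem~\ref{lower}. Throughout, $n\ge2k+1$.

\subsection{The twists}\label{sec:twists}

Take $k$ roses $R_1,\dots,R_k$, each with two petals labelled $a$ and $b$. Join the
vertex of $R_i$ to the vertex of $R_{i+1}$ by an arc $E_i$, with indices taken modulo
$k$. Attach $n-2k-1$ more petals at the midpoint of $E_k$, and call the result $R$.
Identify $F$ with $\pi_1(R)$, based in $R_1$. Let $t=E_1\cdots E_k$, and let $A_i$ be
$\pi_1(R_i)$, joined to the base point along $E_1\cdots E_{i-1}$. The axis of $t$ in
$\widetilde R$ meets the minimal subtree of $A_i$ in one vertex. So
Section~\ref{sec:tw} applies to $A_i$ and $t$, and gives a twisting number $\tw_i$.
For $g\in\Out(F)$ we write $\tw_i(g)=\tw_i(g\widetilde R)$.

Let $\phi$ be the automorphism $a\mapsto aab$, $b\mapsto ab$. It acts on homology by
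$M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Define three elements
of $\Out(F)$ for each $i$ by the following homotopy equivalences of $R$, each of
which fixes everything not mentioned:
\[
f_i=\phi\ \text{ on }R_i,\qquad r_i\colon E_i\mapsto aE_i,\qquad
l_i\colon E_{i-1}\mapsto E_{i-1}a .
\]
Here $a$ is the petal of $R_i$. The elements $r_i$ and $l_i$ are Dehn twists. In the
model $\sharp_n(S^2\times S^1)$ of \cite{Gu}, they are twists about the tori obtained
by tubing the spheres at the ends of $E_i$ and $E_{i-1}$ along $a$. These elements
satisfy two relations.
\begin{enumerate}
\item[(R1)] Elements with different indices $i$ commute.
\item[(R2)] For every $L$, the element $f_i^Lr_if_i^{-L}$ commutes with
$f_i^{-L}l_if_i^{L}$.
\end{enumerate}
Indeed, the two elements in (R2) fix the roses. The first adds $\phi^L(a)$ to the
start of $E_i$, and the second adds $\phi^{-L}(a)$ to the end of $E_{i-1}$.

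A word $g$ in these elements and their inverses sends the loop $t$ to a loop
$u_1E_1\cdots u_kE_k$, with $u_i$ a loop in $R_i$. Let $\tau_i(g)\in H_1(A_i)$ be the
class of $u_i$. Then
\begin{equation}\label{cocycle}
\tau_i(gg')=\tau_i(g)+g_*\tau_i(g').
\end{equation}
Here $g_*=M^e$, where $e$ is the exponent sum of $f_i$ in $g$. We have
$\tau_i(r_i)=\tau_i(l_i)=[a]$, and $\tau_i$ vanishes on the other generators.

\begin{lemma}\label{compute}
For every such word, $\tw_i(g)=-\tau_i(g)$.
\end{lemma}

\begin{proof}
The tree $g\widetilde R$ is the universal cover of $R$ with the marking $g^{-1}$.
Lift this marking to an equivariant map $\widetilde R\to g\widetilde R$. It sends the
minimal subtree of $A_i$, a copy of $\widetilde R_i$, onto the new minimal subtree.
It sends the axis of $t$ to a line that enters this subtree through $E_{i-1}$,
follows a path of class $\tau_i(g^{-1})\in H_1(R_i)$, and leaves through $E_i$. Both
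ends of that path project to the vertex of $R_i$, so the closing arc is trivial. The
marking identifies the class with $g_*\tau_i(g^{-1})\in H_1(A_i)$, which equals
$-\tau_i(g)$ by \eqref{cocycle}.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

We prove a slightly more general statement, which will be used again in
Section~\ref{sec:handle}. Theorem~\ref{lower} is the case $G=\Out(F)$.

\begin{proposition}\label{general}
Let $G$ be a group of type $F_\infty$ with a homomorphism to $\Out(F)$. Suppose that
the elements $f_i,r_i,l_i$ have lifts to $G$ that satisfy {\rm(R1)} and {\rm(R2)}.
Then $\FV^{k+1}_G(V)\succeq\exp(V^{1/k})$.
\end{proposition}

\begin{proof}
We give the lifts the same names, include them in the generating set of $G$, and pull
the functions $\tw_i$ back to $G$. Fix $L\ge1$.

\medskip\noindent{\bf The cycle.}
By (R2), the word
\[
f_i^{L}\,r_i\,f_i^{-2L}\,l_i\,f_i^{2L}\,r_i^{-1}\,f_i^{-2L}\,l_i^{-1}\,f_i^{L}
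\]
of length $\ell=8L+4$ is trivial. Its prefixes form a loop
$\gamma_i\colon\ZZ/\ell\to G$. For $j=(j_1,\dots,j_k)\in(\ZZ/\ell)^k$ put
$g(j)=\gamma_1(j_1)\cdots\gamma_k(j_k)$. By (R1), increasing one coordinate of $j$ by
one moves $g(j)$ by one generator. Let $z$ be the image of the standard triangulation
of the $k$-torus:
\[
z=\sum_{j\in(\ZZ/\ell)^k}\ \sum_{\sigma\in S_k}\sgn(\sigma)\,
\bigl(g(j),\,g(j+e_{\sigma(1)}),\,\dots,\,g(j+e_{\sigma(1)}+\dots+e_{\sigma(k)})\bigr).
\]
This is a $k$-small $k$-cycle of mass at most $k!\,\ell^k$.

Put $u=-M^L[a]$ and $w=-M^{-L}[a]$. By Lemma~\ref{compute} and \eqref{cocycle}, the
vector $\tw_i(g(j))$ depends only on $j_i$. As $j_i$ goes around $\ZZ/\ell$, it
changes only at the four letters $r_i^{\pm1},l_i^{\pm1}$, and takes in turn the values
\[
0,\quad u,\quad u+w,\quad w,\quad 0 .
\]
The area $\Delta=|\det(u,w)|$ of this parallelogram is the lower left entry of
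$M^{2L}$, so $\Delta\ge2^L$.

\medskip\noindent{\bf The cochain.}
Let $(s,s')$ be the linear coordinates on $H_1(A_i;\RR)$ in which $u=(1,0)$ and
$w=(0,1)$. Let $\chi(s)=\max(0,\min(1,s))$. Define a $1$-cochain on $G$ by integrating
along straight segments:
\[
\alpha_i(g,g')=\int_{[\tw_i(g),\,\tw_i(g')]}\chi(s)\,d\chi(s').
\]
Along a segment $\chi(s')$ is monotone, so $|\alpha_i|\le1$. The sum of $\alpha_i$
over the edges of $\gamma_i$ is $1$.

By Green's theorem, $\delta\alpha_i(g_0,g_1,g_2)$ is the signed area, in the
coordinates $(s,s')$, of the part of the unit square covered by the triangle with
vertices $\tw_i(g_0),\tw_i(g_1),\tw_i(g_2)$. The orbit map $G\to\calK$ is Lipschitz.
So Proposition~\ref{area} gives a constant $C(\rho)$, independent of $L$, with
\[
|\delta\alpha_i|\le C(\rho)/\Delta\quad\text{on $\rho$-small triples.}
\]

Let $\Omega=\alpha_1\cup\dots\cup\alpha_k$, that is,
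$\Omega(g_0,\dots,g_k)=\prod_i\alpha_i(g_{i-1},g_i)$. By the Leibniz rule,
$|\delta\Omega|\le kC(\rho)/\Delta$ on $\rho$-small tuples. In a tuple of $z$, the
factor $\alpha_i(g_{i-1},g_i)$ vanishes unless the $i$-th step moves the $i$-th
coordinate. So only the identity permutation contributes to $\Omega(z)$, and
\[
\Omega(z)=\prod_{i=1}^k\ \sum_{j_i\in\ZZ/\ell}
\alpha_i\bigl(\gamma_i(j_i),\gamma_i(j_i+1)\bigr)=1 .
\]

\medskip\noindent{\bf The estimate.}
If $z=\partial c$ and $c$ is $\rho$-small, then
$1=\delta\Omega(c)\le kC(\rho)\mass(c)/\Delta$. Hence $\mass(c)\ge2^L/(kC(\rho))$.
Apply Lemma~\ref{coarse} with $f=\FV^{k+1}_G$. (If $f$ takes the value $\infty$ there
is nothing to prove.) We get constants $c_1>0$ and $C_1$ with
\[
\FV^{k+1}_G(C_1L^k)\ge c_12^L-C_1L^k\quad\text{for all }L\ge1 .
\]
Since $\FV^{k+1}_G$ is nondecreasing, the proposition follows.
\end{proof}

\section{Contracting a ball}

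In this section we prove the following theorem.

\begin{contracttheorem}
There is a constant $C$ such that for every $r\ge1$ there are maps
$\Phi_0,\dots,\Phi_J\colon B(r)\to\Aut(F_n)$, with $J\le e^{Cr}$, such that $\Phi_0$
is constant equal to $1$, $\Phi_J$ is the inclusion, and
\[
d(\Phi_jg,\Phi_jg')\le C\,d(g,g'),\qquad d(\Phi_jg,\Phi_{j+1}g)\le C,\qquad
d(\Phi_j1,1)\le C .
\]
\end{contracttheorem}

\subsection{Gluing copies of a tree}

Let $Y$ be the Cayley tree of a fixed basis $a_1,\dots,a_n$. For $g\in\Aut(F)$, let
$Y_g$ be the Cayley tree of the basis $g(a_1),\dots,g(a_n)$. These trees have vertex
set $F$ and base vertex $1$, and $g\mapsto Y_g$ is an orbit map to $\calA$.

Let $(T,o)$ be a vertex of $\calA$ and let $H\subset T$ be a finite subtree
containing $o$. Take a copy $\{v\}\times T$ of $T$ for each $v\in F$, and identify
\[
(v,x)\sim(va_i,x)\qquad\text{for all }x\in vH,\ 1\le i\le n .
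\]
Call the result $P(T,H)$, with base vertex $(1,o)$. The copies are glued along
nonempty subtrees in the pattern of the tree $Y$. So $P(T,H)$ is a tree, and
$(v,x)=(v',x)$ exactly when $x$ lies in every gluing subtree along the $Y$-geodesic
$[v,v']$. The group $F$ acts diagonally. The projection $P(T,H)\to T$ is equivariant,
so this action is free.

\begin{lemma}\label{glue}
The vertices $[P(T,H)]$ of $\calA$ have the following properties.
\begin{enumerate}
\item If $c\colon T\to T'$ is a pointed collapse, then $[P(T,H)]$ and $[P(T',cH)]$
are at distance at most $1$.
\item Adding one edge to $H$ moves $[P(T,H)]$ by at most $2n$.
\item The vertex $[P(T,\{o\})]$ lies in a finite set that does not depend on $T$.
\item $[P(Y,H)]=Y$ for every $H$.
\item Let $x_l=g(a_l)$. Suppose that $H\subset Y_g$ contains $v^{-1}$ and
$v^{-1}x_l$ for every $l$ and every vertex $v$ of the $Y$-geodesic $[1,x_l]$. Then
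$[P(Y_g,H)]=Y_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The collapse induces a simplicial surjection $P(T,H)\to P(T',cH)$. An edge $e$
that survives in $T'$ lies in $vH$ if and only if $ce$ lies in $v\,cH$. So the induced
map is injective on the edges that it does not collapse. Since the target is a tree, a
segment whose endpoints have the same image is collapsed entirely. Thus the induced
map is a collapse.

(2) Let $e$ be the new edge, and make the new identifications for one $i$ at a time.
Each time, the trees remain glued along subtrees, and we equivariantly identify the
edges $(1,e)$ and $(a_i,e)$. These are distinct and share a vertex. They lie in
different orbits, because they project to the same edge of the free tree $T$. So the
identification is a fold. Folding only the initial halves of the two edges gives a
tree that collapses onto the trees before and after the fold. Hence each of the $n$
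folds moves the vertex by at most $2$.

(3) Let $K\subset T$ be the hull of $o,a_1^{-1}o,\dots,a_n^{-1}o$. The hull of the
base orbit in $P(T,\{o\})$ consists of the translates of $\{1\}\times K$, glued at
these $n+1$ points. Up to subdivision it is determined by the homeomorphism type of
$K$ with its $n+1$ labelled points. There are finitely many types.

(4) Send the vertex $v$ of $Y$ to $(v,v)$, and the edge $[v,va_i]$ to
$\{va_i\}\times[v,va_i]$. This is continuous because $v\in vH$. It is an equivariant
section of the projection, so it embeds $Y$ as the hull of the base orbit.

(5) The edge $[1,x_l]$ of $Y_g$ lies in $vH$ for every vertex $v$ of the $Y$-geodesic
from $1$ to $x_l$. So its copies in $\{1\}\times Y_g$ and $\{x_l\}\times Y_g$ are
identified. Therefore sending $v$ to $(v,v)$ and $[v,vx_l]$ to $\{v\}\times[v,vx_l]$
gives a continuous equivariant section. We conclude as in (4).
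\end{proof}

\subsection{Proof of Theorem \ref{contract}}

\begin{proof}
Below, $C$ denotes constants that do not depend on $r$. The trees $Y_g$ with
$g\in B(r)$ lie in a ball of radius $r'=Cr$ about $Y$ in $\calA$. Let $\calB$ be the
ball of radius $3r'$ about $Y$. It has at most $e^{Cr}$ vertices, and it contains all
geodesics between these trees.

Let $W\subset F$ consist of the elements $v^{-1}$ and $v^{-1}x_l$ of
Lemma~\ref{glue}(5), for all $g\in B(r)$. In particular $1\in W$. There are at most
$e^{Cr}$ such $g$, and each $x_l$ has $Y$-length at most $e^{Cr}$. So $W$ has at most
$e^{Cr}$ elements, each of $Y$-length at most $e^{Cr}$. For $T\in\calB$, let $H(T)$ be
the hull of $Wo$. Along an edge of $\calA$, the number of edges of $[o,wo]$ changes by
a bounded factor, since the collapsed subtrees have bounded size. Hence $H(T)$ has at
most $e^{Cr}$ edges.

We now grow all the trees $H(T)$ at once, in an order that is compatible with
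collapses. For an edge $e$ of $T$, put
\[
U(e)=\{w\in F : e\text{ separates }o\text{ from }wo\}.
\]
Every direction in $T$ meets $Fo$, and vertices outside $Fo$ have valence at least
three. It follows that distinct edges of $T$ have distinct sets $U(e)$, and that
$U(e)\supsetneq U(e')$ when $e$ lies between $o$ and $e'$. A collapse does not change
$U(e)$ for a surviving edge $e$. Also, $e\subset H(T)$ if and only if $U(e)$ meets $W$.

List the sets $U(e)$, for $T\in\calB$ and $e\subset H(T)$, as $U_1,\dots,U_N$, with
each set placed before its proper subsets. Then $N\le e^{Cr}$. For $T\in\calB$ and
$0\le j\le N$, let $H^j(T)$ be the union of $o$ and the edges $e$ with
$U(e)\in\{U_1,\dots,U_j\}$. By the previous paragraph:
\begin{itemize}
\item $H^j(T)$ is a subtree, $H^0(T)=\{o\}$ and $H^N(T)=H(T)$;
\item $H^{j+1}(T)$ has at most one edge more than $H^j(T)$;
\item a collapse $T\to T'$ between vertices of $\calB$ sends $H^j(T)$ onto $H^j(T')$.
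\end{itemize}
Put $\Psi_j(T)=[P(T,H^j(T))]$. By Lemma~\ref{glue}, each $\Psi_j$ sends adjacent
vertices of $\calB$ to equal or adjacent vertices, and fixes $Y$. The maps $\Psi_j$
and $\Psi_{j+1}$ differ by at most $2n$. The image of $\Psi_0$ lies in a fixed finite
set, and $\Psi_N(Y_g)=Y_g$ for $g\in B(r)$.

Compose the maps $g\mapsto\Psi_j(Y_g)$ with a fixed quasi-inverse $\calA\to\Aut(F)$ of
the orbit map. Put the constant map before this list and the inclusion after it. The
resulting maps have the required properties. (The additive error in the Lipschitz
bound is absorbed because $d(g,g')\ge1$ for $g\ne g'$.)
\end{proof}

\section{Filling cycles}

In this section we prove the main theorem.

\begin{maintheorem}
Let $k\ge1$, $n\ge 2$, and let $G$ be $\Aut(F_n)$ or $\Out(F_n)$. Then
$\FV^{k+1}_G(V)\preceq\exp(V^{1/k})$, and the two sides are equivalent if $n\ge2k+1$.
For $k\ge3$ both statements hold for $\delta^k_G$, and for $k=2$ the first one does.
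\end{maintheorem}

We first fill a cycle by few tuples of diameter about $V^{1/k}$. We then subdivide
these tuples using Theorem~\ref{contract}.

\subsection{Filling by large tuples}

The following proposition holds in any finitely generated group $G$.

\begin{proposition}\label{width}
Let $k,\rho,V\ge1$. Every $\rho$-small $k$-cycle $z$ of mass at most $V$ bounds a chain
of mass at most $2^kV$ whose tuples have diameter at most $7k\rho V^{1/k}$.
\end{proposition}

\begin{proof}
Let $S_0$ be the set of tuples that occur in $z$, and let $Z$ be the set of their
entries. Put $m=\lfloor V^{1/k}\rfloor+1$ and $D=k(m+1)\rho\le3k\rho V^{1/k}$. A
\emph{labelling} is a map $\lambda\colon Z\to Z$ that moves each point by at most $D$.
For $i=1,\dots,k$ in turn, choose a labelling $\lambda_i$ that minimizes the
cardinality of
\[
S_i=\{(g_0,\dots,g_k)\in S_{i-1} : \lambda_i(g_{i-1})\ne\lambda_i(g_i)\}.
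\]

\medskip\noindent{\bf Step 1: $S_k$ is empty.}
Fix $p\in Z$. Let $N_i(r)$ be the number of tuples in $S_i$ with $d(p,g_0)\le r$. We
claim that
\begin{equation}\label{local}
m\,N_i(r)\le N_{i-1}\bigl(r+(m+1)\rho\bigr)\qquad\text{whenever }r+(m+1)\rho\le D .
\end{equation}
For $s=1,\dots,m$, let $B_s$ be the closed ball of radius $r+s\rho$ about $p$. Change
$\lambda_i$ to be constant equal to $p$ on $Z\cap B_s$. This is again a labelling. The
change removes from $S_i$ all the tuples counted by $N_i(r)$, since they lie in $B_s$.
It adds only tuples of $S_{i-1}$ for which exactly one of $g_{i-1},g_i$ lies in $B_s$.
By minimality there are at least $N_i(r)$ tuples of this kind. Since
$d(g_{i-1},g_i)\le\rho$, a tuple is of this kind for at most one $s$, and then
$d(p,g_0)\le r+(m+1)\rho$. Summing over $s$ proves \eqref{local}.

Applying \eqref{local} $k$ times gives $N_k(0)\le N_0(D)/m^k\le V/m^k<1$. This holds
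for every $p$, so $S_k=\emptyset$.

\medskip\noindent{\bf Step 2: the filling.}
Multiply chains by concatenating tuples. Then
$\partial(xy)=(\partial x)y+(-1)^{|x|}x\,\partial y$, where $|x|$ is the number of
entries of $x$. For $\sigma=(g_0,\dots,g_j)$ with entries in $Z$, and
$0\le i\le\min(j,k)$, put
\[
Q_i(\sigma)=\prod_{\nu=1}^{i}\bigl(\lambda_\nu(g_\nu)-\lambda_\nu(g_{\nu-1})\bigr).
\]
The differences are formal differences of $1$-tuples, the product is taken in
increasing order of $\nu$, and $Q_0$ is the empty tuple. Each factor has zero boundary,
so $\partial Q_i(\sigma)=0$. Define
\[
I_i(\sigma)=Q_i(\sigma)\,(g_i,\dots,g_j),\qquad
h_i(\sigma)=Q_i(\sigma)\,\lambda_{i+1}(g_i)\,(g_i,\dots,g_j),
\]
the second only for $i<k$. We claim that for $j=k$ and $i<k$,
\begin{equation}\label{homotopy}
(-1)^i(\partial h_i+h_i\partial)\sigma=I_i(\sigma)+I_{i+1}(\sigma).
\end{equation}
Write $Q=Q_i(\sigma)$, $\lambda=\lambda_{i+1}$ and $\tau=(g_{i+1},\dots,g_k)$. The
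product rule gives
\[
(-1)^i\partial h_i\sigma
=I_i(\sigma)-Q\,\lambda(g_i)\,\tau+Q\,\lambda(g_i)\,g_i\,\partial\tau .
\]
As a function of $(g_0,\dots,g_i)$, the expression $Q_i$ is a cup product of
coboundaries, and hence is a cocycle. So the alternating sum of its values on the faces
of $\sigma$ that omit one of $g_0,\dots,g_i$ is $(-1)^iQ$. The remaining faces omit an
entry of $\tau$. Therefore
\[
(-1)^ih_i\partial\sigma=Q\,\lambda(g_{i+1})\,\tau-Q\,\lambda(g_i)\,g_i\,\partial\tau .
\]
Adding the two lines proves \eqref{homotopy}.

Now $I_0z=z$, and $I_kz=0$ by Step 1. Since $\partial z=0$, multiplying
\eqref{homotopy} by $(-1)^i$ and summing gives $z=\partial\sum_{i<k}h_iz$. This chain
has mass at most $\sum_{i<k}2^iV\le2^kV$. Its tuples have diameter at most
$2D+\rho\le7k\rho V^{1/k}$.
\end{proof}

\subsection{Subdividing large tuples}

From now on $G=\Aut(F_n)$.

\begin{lemma}\label{cone}
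For $j\ge0$ and $\rho\ge1$ there are $\rho'$ and $C$ with the following property. Every
$\rho$-small $j$-cycle $z$ supported within distance $r\ge1$ of a point bounds a
$\rho'$-small chain of mass at most $e^{Cr}\mass(z)$, supported within distance $Cr$ of
that point.
\end{lemma}

\begin{proof}
We may translate the point to $1$. Take the maps $\Phi_0,\dots,\Phi_J$ of
Theorem~\ref{contract}. The prism operator
\[
(g_0,\dots,g_j)\mapsto\sum_{i=0}^j(-1)^i
(\Phi_\nu g_0,\dots,\Phi_\nu g_i,\Phi_{\nu+1}g_i,\dots,\Phi_{\nu+1}g_j)
\]
sends $z$ to a chain with boundary $\Phi_{\nu+1}z-\Phi_\nu z$. The cycle $\Phi_0z$ is a
multiple of $(1,\dots,1)$, and bounds the same multiple of the constant tuple with one
more entry. Add up these chains. The sum fills $z$ and has mass at most
$((j+1)J+1)\mass(z)$. The three inequalities of Theorem~\ref{contract} bound the
diameters of its tuples and their distance from $1$.
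\end{proof}

\begin{lemma}\label{subdivide}
For $k,\rho\ge1$ there are $\rho'$, $C$ and a chain map $\Theta$ from $C_*(G)$ to
itself, defined in degrees at most $k+1$, such that:
\begin{enumerate}
\item $\Theta$ fixes every $\rho$-small tuple;
\item if $\sigma$ has diameter $r$, then $\Theta\sigma$ is $\rho'$-small, has mass at
most $e^{C(r+1)}$, and is supported within distance $C(r+1)$ of the first entry of
$\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be the identity in degrees $-1$ and $0$, and proceed by induction on the
degree. If $\sigma$ is $\rho$-small then so are its faces, and we put
$\Theta\sigma=\sigma$. Otherwise $\Theta\partial\sigma$ is a uniformly small cycle. By
induction, its mass is at most exponential in $r+1$, and its distance from the first
entry of $\sigma$ is at most linear in $r+1$. Let $\Theta\sigma$ be the filling given by
Lemma~\ref{cone}. The constants increase with the degree, but there are only $k+1$
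steps.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Let $z$ be a $\rho$-small $k$-cycle in $\Aut(F_n)$ of mass at most $V$, with
$\rho,V\ge1$. Let $c$ be the filling from Proposition~\ref{width}, and let $\Theta$ be
as in Lemma~\ref{subdivide}. Then $\partial\Theta c=\Theta z=z$. The chain $\Theta c$ is
$\rho'$-small, and
\[
\mass(\Theta c)\le 2^kV\exp\bigl(C(7k\rho V^{1/k}+1)\bigr)\le\exp(C'V^{1/k}),
\]
where $\rho'$ and $C'$ do not depend on $z$ or $V$. By Lemmas~\ref{coarse}
and~\ref{section},
\[
\FV^{k+1}_{\Out(F_n)}(V)\preceq\FV^{k+1}_{\Aut(F_n)}(V)\preceq\exp(V^{1/k})
\]
for all $n\ge2$. If $n\ge2k+1$, Theorem~\ref{lower} shows that these three functions
are equivalent. The statements about $\delta^k$ follow from \eqref{compare}.
\end{proof}

\section{Cycles in the handlebody group}\label{sec:handle}

In this last section we realize the twists of Section~\ref{sec:twists} by
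homeomorphisms of a handlebody.

\begin{handletheorem}
If $n\ge 2k+1$, then $\FV^{k+1}_{\mathcal H_n}(V)\succeq\exp(V^{1/k})$.
\end{handletheorem}

\begin{proof}
Let $\Sigma$ be a one-holed torus, with a disk $D$ in its interior and a base point in
$D$. Write $\pi_1(\Sigma)=\langle a,b\rangle$. Since $\det M=1$, the automorphism
$\phi$ is induced by a homeomorphism $\psi$ of $\Sigma$ that fixes $\partial\Sigma$ and
$D$ pointwise.

Take $k$ copies $\Sigma_i\times[0,1]$ of $\Sigma\times[0,1]$. Join $D_i\times\{1\}$ to
$D_{i+1}\times\{0\}$ by a $1$-handle, with indices modulo $k$. Attach $n-2k-1$ more
$1$-handles to the side of the last one, making all attachments orientably. The result
is a handlebody of genus $n$ with spine $R$, where $R_i$ lies in
$\Sigma_i\times\{1/2\}$. The action on $\pi_1$ gives a homomorphism
$\mathcal H_n\to\Out(F)$.

Lift $f_i$ to $\psi\times\mathrm{id}$ on $\Sigma_i\times[0,1]$. To lift $r_i$, take an
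isotopy of $\Sigma$ rel $\partial\Sigma$ that starts at the identity, drags $D$ once
around $a$, and returns it pointwise. Apply this isotopy level by level on
$\Sigma_i\times[2/3,1]$. Lift $l_i$ in the same way on $\Sigma_i\times[0,1/3]$, starting
from the level $1/3$ and dragging $D$ around $a^{-1}$. All these homeomorphisms fix
$D_i\times\{0,1\}$ pointwise, so they extend by the identity.

Lifts with different indices have disjoint supports, which gives (R1). The lift of
$f_i$ preserves levels. So the two elements in (R2) are supported in
$\Sigma_i\times[2/3,1]$ and $\Sigma_i\times[0,1/3]$, and they commute.
Proposition~\ref{general} now applies.
\end{proof}

\end{document}
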